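# Few models imply excellence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$. We prove that a complete sentence of $L_{\omega_1,\omega}$ with an uncountable model is either excellent or has the maximal number $2^{\aleph_n}$ of models in some $\aleph_n$, $n\ge1$. Shelah's theorem of 1983 has a covering number for the weak diamond in place of $2^{\aleph_n}$.

The main step concerns abstract elementary classes with an independence relation. If $2^\lambda<2^{\lambda^+}<2^{\lambda^{++}}$ and independent amalgamation in $\lambda$ is not unique, then there are $2^{\lambda^{++}}$ models in $\lambda^{++}$. No pcf theory is used, and nothing is assumed about the saturation of the weak diamond ideal.

---

In [Sh:87a] and [Sh:87b] Shelah proved, under the weak GCH, that a complete sentence which is not excellent has many models in some $\aleph_n$. The lower bound is not $2^{\aleph_n}$ but a covering number for the weak diamond, whose variants are now written $\mu_{\rm wd}$ and $\mu_{\rm unif}$. The exposition in [Bal09] accordingly derives excellence from "very few" models rather than from "few".

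The loss occurs in the passage from non-uniqueness of amalgamation in $\lambda$ to many models in $\lambda^{++}$. It reappears for abstract elementary classes in [Sh:576], and it is the third point raised at the start of [Sh:603], where pcf theory recovers the full number in a different step. The systematic treatment in [Sh:838] also ends with $\mu_{\rm unif}$. Above $\beth_\omega$ this cardinal has the maximal value by [Sh:460]. At the $\aleph_n$ this is, to our knowledge, not known.

We prove the two-dimensional non-structure theorem with the full number $2^{\lambda^{++}}$ (Theorem 1.16). We deduce that fewer than $2^{\aleph_n}$ models in each $\aleph_n$ suffice for excellence (Theorem 1.20).

Several ideas come from earlier work of Shelah. Trees in which one side realizes a type and the other omits it are used in [Sh:603]. The counting in 1.7 adapts the argument for failure of amalgamation in [Sh:88r, §3]. Our predictable sequences replace the amalgamation choice functions of [Sh:576, §3], and the division in 1.10 is a form of the delayed uniqueness of [Sh:838]. The new step is 1.15. It shows that once no further commitment can exclude a type over a given model, the remaining types can be realized whatever the commitments are. The weak diamond colouring then depends only on initial segments of the two models being compared, and this removes the covering number.

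We assume the basics of abstract elementary classes. The results on atomic classes that we quote are stated in 1.17 and 1.18.

**1.1 Context.** $\mathfrak K$ is an abstract elementary class with $LS(\mathfrak K)\le\lambda$ and vocabulary of size $\le\lambda$. Put $\nu=\lambda^+$ and $\kappa=\lambda^{++}$. A model is *small* if it has size $\lambda$, and *big* if it has size $\nu$. We write $\le$ for $\le_{\mathfrak K}$, and all embeddings are $\le_{\mathfrak K}$-embeddings.

A *limit over $B$* is the union of an $\omega$-chain of small models which starts with $B$ and in which each model is universal over its predecessor. A *limit model* is a limit over some $B$. We assume the following.

- (a) Small models exist and have joint embedding. None is maximal, and each has a universal small extension.
- (b) A relation "$A\downarrow_BC$ in $R$" is given for small $B\le A,C\le R$. It is preserved and reflected by embeddings of $R$ into small models, so we usually omit $R$. It is symmetric in $A$ and $C$, implies $A\cap C=B$, and implies $A'\downarrow_BC$ whenever $B\le A'\le A$.
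- (c) Any small $B\le A,C$ have an *independent amalgam*: a small $R\ge C$ with an embedding $f:A\to R$ over $B$ such that $f(A)\downarrow_BC$.
- (d) Suppose $\alpha<\nu$ and $\langle B_i,A_i:i\le\alpha\rangle$ is an *independent chain*. This means that both sequences are increasing continuous chains of small models, $B_i\le A_i$, and $A_i\downarrow_{B_i}B_{i+1}$ in $A_{i+1}$. Then $A_0\downarrow_{B_0}B_\alpha$.
- (e) If in (d) the ordinal $\alpha$ is a limit and $A_i$ is a limit over $B_i$ for all $i<\alpha$, then $A_\alpha$ is a limit over $B_\alpha$.

We refer to (d) for $\alpha=2$ as transitivity.

**1.2 Definition.** 1) A *tuple* is a function from a member of $H(\nu)$ into a model. Two tuples have the same *type*, $\operatorname{tp}(a)=\operatorname{tp}(a')$, if small submodels containing them embed into a common small model in a way that identifies $a$ with $a'$. This is an equivalence relation by 1.1(c). We write $\operatorname{tp}(a/C)=\operatorname{tp}(a'/C)$ if the two embeddings can also be taken to agree on $C$. A small model $A$ is treated as the tuple $\operatorname{id}_A$.

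2) Given small $B\le A,C$, a *free type* of $A$ over $C$ is the type of $A$ over $C$ in an independent amalgam over $B$. We say that *uniqueness holds* if there is only one free type whenever $B$ is a limit model.

3) For big $M$, $\langle M^i:i<\nu\rangle$ denotes a filtration by small submodels. "Almost all $i$" means all $i$ in a club of $\nu$. The model $M$ is *saturated* if every small extension of a small $B\le M$ embeds into $M$ over $B$.

4) For big $M$, $A\downarrow_BM$ means that $A\downarrow_BC$ for all small $C$ with $B\le C\le M$. For big $M\le N$, let $M\le^*N$ mean that $N^i\downarrow_{M^i}M$ for almost all $i$.

**1.3 Claim.** 1) The limit over a small $B$ is unique up to isomorphism over $B$, and it is a limit over every small $B'\le B$. All limit models are isomorphic.

2) Saturated big models exist. Each has a filtration in which $M^0$ is a limit model and $M^j$ is a limit over $M^i$ whenever $i<j$. Conversely, if $M^j$ is a limit over $M^i$ for all $i<j$ in a club, then $M$ is saturated.

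3) The relation $\le^*$ is a partial order. The union of a continuous $\le^*$-chain of saturated big models of length $<\kappa$ is saturated and is a $\le^*$-upper bound.

*Proof.* 1) Use back-and-forth, amalgamation and joint embedding, respectively.

2) Choose each $M^{i+1}$ to be a limit over $M^i$, inside the given model if there is one. By 1.1(b),(c) we always have $A\downarrow_BB$. So 1.1(e) with a constant sequence of bases handles limit $j$. The converse follows from amalgamation.

3) Let $M\le^*N\le^*N'$. For $i<j$ in a club, symmetry gives $M^j\downarrow_{M^i}N^i$ and $N^j\downarrow_{N^i}N'^i$. Hence $M^j\downarrow_{M^i}N'^i$.

Now let $M$ be the union of a chain $\langle M_\alpha:\alpha<\delta\rangle$ as stated. We may assume that $\delta\le\nu$ is regular. Put $\delta_i=\min(\delta,i)$. For $i<j$ in a suitable club, $M^i=\bigcup_{\alpha<\delta_i}M^i_\alpha$, and the pairs $(M^i_\alpha,M^j_\alpha)$ for $\alpha<\delta_i$ form an independent chain. By 1.1(d), $M^j_\alpha\downarrow_{M^i_\alpha}M^i$ for $\alpha<\delta_i$. Thus $M_\alpha\le^*M$.

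If $\delta=\nu$, saturation of $M$ is immediate. If $\delta<\nu$, then 1.1(e) shows that $M^j$ is a limit over $M^i$ for $i<j$ in a club, and (2) applies. $\square_{1.3}$

**1.4 Claim.** Let $M$ be saturated and let $E\subseteq\nu$ be a club with first element $i_0$. Write $i^+$ for the next element of $E$ after $i$. Let $N^{i_0}$ be a limit over $M^{i_0}$ with $N^{i_0}\cap M=M^{i_0}$. Then $N^{i_0}$ can be continued to an increasing continuous chain $\langle N^i:i\in E\rangle$, with union $N$, so that:

- (a) $N$ is saturated, and for every $i\in E$ the model $N^i$ is a limit over $M^i$ and $N^i\downarrow_{M^i}M$;
- (b) after $N^i$ has been built, we may prescribe any $C$ with $M^i\le C\le M^{i^+}$ and any free type of $N^i$ over $C$ with base $M^i$, and this type will be $\operatorname{tp}(N^i/C)$.

*Proof.* Let $R$ be an amalgam representing the prescribed type. Amalgamate $R$ and $M^{i^+}$ independently over $C$, and let $N^{i^+}$ be a limit over the result. By disjointness we can arrange that $N^i\le N^{i^+}$ and $N^{i^+}\cap M=M^{i^+}$. Transitivity gives $N^i\downarrow_{M^i}M^{i^+}$. Clause (a) follows from 1.1(d),(e) and 1.3(2). $\square_{1.4}$

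We shall often offer two types at each step and let a sequence $\eta\in{}^\nu2$ select one by the value $\eta(i)$. The resulting model is called $N_\eta$. The construction is done along the tree ${}^{\nu>}2$, so $N^i_\eta$ and the two types offered at $i$ depend only on $\eta\restriction i$.

In these arguments we rename elements so that the big models at hand have universes contained in $\nu$, with complements of size $\nu$. Then $N^i=N\cap i$ for almost all $i$.

$$*\qquad*\qquad*$$

**1.5 Fact** ([DvSh:65]; see also [Sh:88r, §0]). Suppose $2^\mu<2^{\mu^+}$. There are $\mu^+$ pairwise disjoint sets $S\subseteq\mu^+$ with the following property. For every $F:{}^{\mu^+>}H(\mu^+)\to2$ there is $g:\mu^+\to2$ such that, for every $D:\mu^+\to H(\mu^+)$, the set $\{\delta\in S:F(D\restriction\delta)=g(\delta)\}$ is stationary.

**1.6 Definition.** 1) A *scheme* is a nonempty preordered class of *positions* $t$, each carrying a big model $M_t$, such that:

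- (a) $s\le t$ implies $M_s\le M_t$, and isomorphisms of models act on positions and preserve the order;
- (b) every increasing sequence of positions of length $<\kappa$ whose models form a continuous chain has an upper bound whose model is the union.

2) A *test over* a big model $M$ is a class $\tau$ of big extensions of $M$ such that, if $N\in\tau$ embeds over $M$ into a big $N'$, then $N'\in\tau$.

3) Let $M\le M_s$. A test $\tau$ over $M$ is *possible above $s$* if $M_t\in\tau$ for some $t\ge s$. We say that $s$ *decides* $M$ if every test over $M$ which is possible above $s$ is possible above every $t\ge s$. This property passes to extensions of $s$.

**1.7 Claim.** Assume $2^\nu<2^\kappa$. Suppose we have a scheme and an isomorphism-invariant family of tests, called *special*, such that:

- $(*)_1$ for every $t$ there are $t_0\ge t$ and a special test over $M_t$ which is possible above $t$ but not above $t_0$;
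- $(*)_2$ if $s$ decides $M$, $s\le t$ and $M_{t'}=M_t$, then every special test over $M$ which is possible above $s$ is possible above $t'$.

Then $I(\kappa,\mathfrak K)=2^\kappa$.

*Proof.* By $(*)_1$, every position has an extension with a strictly larger model. In both cases below we build an increasing tree $\langle t_\sigma:\sigma\in{}^{\kappa>}2\rangle$ whose models $M_\sigma$ increase strictly and continuously. For $\eta\in{}^\kappa2$, let $M_\eta$ be the union along $\eta$.

*Case 1: there is $s$ such that no extension of $s$ decides $M=M_s$.*

Start the tree at $s$. At $\sigma$, choose a test over $M$ and two extensions of $t_\sigma$ so that $M_{\sigma^\frown1}$ belongs to the test, while the test is impossible above $t_{\sigma^\frown0}$. Every big submodel of $M_\eta$ lies in some $M_{\eta\restriction\beta}$. Hence the $M_\eta$ are pairwise non-isomorphic over $M$. There are at most $\kappa^\nu=2^\nu<2^\kappa$ embeddings of $M$ into a model of size $\kappa$, so the conclusion follows.

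*Case 2: otherwise.*

At $\sigma$, use $(*)_1$ to choose a special test $\tau_\sigma$ over $M_\sigma$ and two extensions so that $M_{\sigma^\frown1}\in\tau_\sigma$ and $\tau_\sigma$ is impossible above $t_{\sigma^\frown0}$. Extending further, arrange that $t_{\sigma^\frown0}$ decides $M_\sigma$. Let the universe of each $M_\sigma$ be an ordinal below $\kappa$.

Suppose $\sigma,\sigma'\in{}^\delta2$, both $M_\sigma$ and $M_{\sigma'}$ have universe $\delta$, and $h:M_\sigma\to M_{\sigma'}$ is an isomorphism. Put
$$F(\sigma,\sigma',h)=0\iff h(\tau_\sigma)\text{ is possible above }t_{\sigma'^\frown0}.$$
Give $F$ the value $1$ in all other cases. By 1.5 choose disjoint sets $S_\xi$ and corresponding functions $g_\xi$ for $F$, where $\xi<\kappa$. For $X\subseteq\kappa$, let $\eta_X$ agree with $g_\xi$ on $S_\xi$ for $\xi\in X$, and be $0$ elsewhere.

Let $\xi\in X\setminus Y$, $\eta=\eta_X$ and $\rho=\eta_Y$. Suppose $f:M_\eta\to M_\rho$ is an isomorphism. For $\delta$ in a club $C$, both $M_{\eta\restriction\delta}$ and $M_{\rho\restriction\delta}$ have universe $\delta$, and $f[\delta]=\delta$. Choose $\delta\in C\cap S_\xi$ with
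$$\eta(\delta)=F(\eta\restriction\delta,\rho\restriction\delta,f\restriction\delta).$$
We have $\rho(\delta)=0$. Put $\tau=\tau_{\eta\restriction\delta}$ and $s=t_{\rho\restriction(\delta+1)}$, and take $\beta\in C$ above $\delta$.

If $\eta(\delta)=1$, then $M_{\rho\restriction\beta}\in f(\tau)$. So $f(\tau)$ is possible above $s$, contradicting the value of $F$.

If $\eta(\delta)=0$, then $f(\tau)$ is possible above $s$. Apply $(*)_2$ with $t=t_{\rho\restriction\beta}$ and $t'=f(t_{\eta\restriction\beta})$. It follows that $\tau$ is possible above $t_{\eta\restriction\beta}$, contradicting the construction. $\square_{1.7}$

**1.8 Definition.** Take the vocabulary to lie in $H(\nu)$, and fix a well-ordering of $H(\nu)$. "Least" refers to this ordering. A function on $H(\nu)$ is *definable* if it is definable without parameters from $\in$, the well-ordering, and the restrictions of $\mathfrak K$, $\le$ and $\downarrow$ to $H(\nu)$. We identify a type with its least representative $(R,c)\in H(\nu)$, where $c$ is a tuple in the small model $R$.

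The *predictable* sequences form the smallest family of sequences $\langle x_i:i<\nu\rangle$ of members of $H(\nu)$ such that:

- (a) $\langle d\restriction i:i<\nu\rangle$ is predictable for every $d:\nu\to H(\nu)$;
- (b) if $\langle x_i\rangle$ is predictable and $G$ is definable, then $\langle G(x_i)\rangle$ is predictable;
- (c) if $\langle x^\alpha_i:i<\nu\rangle$ is predictable for each $\alpha<\nu$, then so is $\langle\langle x_i^\alpha:\alpha<i\rangle:i<\nu\rangle$;
- (d) a sequence which agrees with a predictable one for almost all $i$ is predictable.

We say "$x_i$ is predictable" when the sequence is, and we require $x_i$ to be defined only for almost all $i$.

Constant sequences are predictable. So are filtrations of big models contained in $\nu$, and the restrictions $e\restriction i$ of any partial function $e$ from $\nu$ to $\nu$. A definable function of finitely many predictable sequences is predictable. Restricting or reindexing a type is a definable operation.

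**1.9 Claim.** Assume $2^\lambda<2^\nu$. For every $\mathbf c:\nu\times H(\nu)\to2$ there is $\eta\in{}^\nu2$ such that no predictable sequence satisfies $\mathbf c(i,x_i)=\eta(i)$ for almost all $i$.

*Proof.* A *term* is a well-founded labelled tree $T\subseteq{}^{\omega>}\nu$ with three kinds of nodes:

- a leaf is labelled by a function $d:\nu\to H(\nu)$;
- a unary node has just the successor with index $0$, and is labelled by a formula defining a function;
- a collecting node has all $\nu$ successors.

For $0<i<\nu$, obtain $T\restriction i\in H(\nu)$ by keeping the nodes in ${}^{\omega>}i$ and restricting the leaf labels to $i$. Evaluate it by recursion. A leaf returns its label, a unary node applies its function, and a collecting node returns the sequence of values of its successors. Let $\operatorname{val}(T\restriction i)$ be the value at the root.

For every predictable sequence there is a term $T$ with $x_i=\operatorname{val}(T\restriction i)$ for almost all $i$. This follows by induction on Definition 1.8, using a diagonal intersection in clause (c).

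For limit $i$, the sequence $\langle T\restriction j:j<i\rangle$ determines $T\restriction i$. Apply 1.5 to a function satisfying
$$F(\langle T\restriction j:j<i\rangle)=1-\mathbf c(i,\operatorname{val}(T\restriction i)),$$
and let $\eta$ be the resulting $g$. $\square_{1.9}$

The function $\mathbf c$ need not be definable. It may depend on anything fixed before $\eta$ is chosen.

$$*\qquad*\qquad*$$

From here to 1.16, assume $2^\lambda<2^\nu<2^\kappa$.

**1.10 Definition.** A *determining square* is a quadruple $(B,A,C,R)$ of small models such that:

- (a) $B$ is a limit model, $A$ is a limit over $B$, and $A\downarrow_BC$ in $R$;
- (b) for every small $C'\ge C$, all independent amalgams of $R$ and $C'$ over $C$ give $A$ the same type over $C'$.

**1.11 Claim.** If uniqueness fails and there is a determining square, then $I(\kappa,\mathfrak K)=2^\kappa$.

*Proof.* Use the scheme of saturated big models ordered by $\le^*$, and call all tests special. Here $(*)_2$ is immediate, since $t'=t$. We prove $(*)_1$ for a saturated $M$, filtered as in 1.3(2).

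Let $(B,A,C,R)$ be a determining square. If $R_1$ is an independent amalgam of $R$ and $C_1$ over $C$, then $(B,A,C_1,R_1)$ is again determining, by transitivity. So we may assume that $C$ is a limit over $B$.

Build $N$ by 1.4 with $E=\nu$. At step $i$, identify $B,A,C$ with $M^i,M^{i+1},N^i$ by 1.3(1), and prescribe the type given by $R$. Since $N$ is saturated, there is $R^i\le N$ such that $(M^i,M^{i+1},N^i,R^i)$ is determining.

If $N\le^*N'$, then $R^i\downarrow_{N^i}N'^i$ for almost all $i$. For those $i$, the type of $M^{i+1}$ over $N'^i$ is a fixed function of $i$ and the structure $N'^i$.

Free types extend to larger models on either side, by existence, transitivity and symmetry. Since uniqueness fails, every limit over $M^i$ therefore has two distinct free types over $M^{i+1}$. Use 1.4 to build the models $N_\eta$, offering two such types $r^0_{\eta\restriction i}\ne r^1_{\eta\restriction i}$ at step $i$.

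By the preceding observation about $N'$, there is a single function $\mathbf c$ with the following property. Whenever $N\le^*N'$ and $e$ embeds $N_\eta$ into $N'$ over $M$,
$$\mathbf c\bigl(i,(\eta\restriction i,N'^i,e\restriction i)\bigr)=\eta(i)\quad\text{for almost all }i.$$
Indeed, these arguments determine $\operatorname{tp}(e\restriction N^i_\eta/M^{i+1})$, and $\mathbf c$ returns $0$ exactly when this type is $r^0_{\eta\restriction i}$.

The arguments are predictable. Choose $\eta$ for $\mathbf c$ by 1.9. Then the test "$N_\eta$ embeds over $M$" is possible above $M$ and impossible above $N$. Now apply 1.7. $\square_{1.11}$

When there is no determining square, we let each position carry a commitment on future amalgamations.

**1.12 Definition.** 1) A *committed position* is $t=(M_t,\langle a^t_i:i<\nu\rangle)$, where $M_t$ is a saturated big model and:

- (a) for almost all $i$, the range of the tuple $a^t_i$ is a small model $P^t_i$ with $M^i_t\le P^t_i\le M_t$;
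- (b) $\operatorname{tp}(e\restriction i,a^t_i)$ is predictable for every partial function $e$ from $\nu$ to $M_t$.

It suffices to check (b) for one $e$ onto $M_t$. Any other has the form $e\circ h$, and almost all $i$ are closed under $h$.

2) Put $s\le t$ if $M_s\le^*M_t$, $P^s_i\subseteq P^t_i$ for almost all $i$, and $\operatorname{tp}(a^s_i,a^t_i)$ is predictable.

3) Let $c$ be a tuple in a big extension of $M$. The test $\tau(c/M)$ consists of the big $N\ge M$ containing a tuple $c'$ such that $\operatorname{tp}(c'/D)=\operatorname{tp}(c/D)$ for every small $D\le M$. From now on these are the special tests.

**1.13 Claim.** 1) If $s\le t$, then $\operatorname{tp}(e\restriction i,a_i^s)$ is predictable for every partial function $e$ from $\nu$ to $M_t$.

2) The committed positions form a scheme.

3) Suppose $M_s\le^*N$, $N$ is saturated, and $\operatorname{tp}(N^i,a^s_i)$ is predictable, where $N\subseteq\nu$. Then $N=M_t$ for some $t\ge s$.

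4) Given $s$ and small $D_i\le M_s$ for $i<\nu$, there is $t\ge s$ with $M_t=M_s$ such that, for almost all $i$, $P^t_i$ contains $D_i$ and is a limit over $P^s_i$.

5) Given $s$, a small $B\le M_s$ and a small $A\ge B$, there are $t\ge s$ and an embedding $f:A\to M_t$ over $B$ with $f(A)\downarrow_BM_s$. We may require that $M^i_t$ be a limit over $M^i_s$ for almost all $i$.

*Proof.* 1) Suppose the range of $a'$ is a small submodel containing the ranges of $c$ and $a$. Then $\operatorname{tp}(c,a')$ and $\operatorname{tp}(a,a')$ specify that submodel and locate $c$ and $a$ in it. So $\operatorname{tp}(c,a)$ is a definable function of these two types. Apply this with $a'=a^t_i$.

2) Transitivity of the order follows from the same observation. For a saturated $M\subseteq\nu$, the tuples $a_i=\operatorname{id}_{M^i}$ give a position. Clause 1.6(1)(a) is clear.

For 1.6(1)(b), let $\langle t_\alpha:\alpha<\delta\rangle$ be given, where we may assume that $\delta\le\nu$ is regular. Let $M$ be the union of the models, to which 1.3(3) applies. Put $\delta_i=\min(\delta,i)$, and let $a_i$ be the concatenation of the tuples $a_i^{t_\alpha}$ for $\alpha<\delta_i$.

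For almost all $i$, the range of $a_i$ is the union of the chain $\langle P_i^{t_\alpha}:\alpha<\delta_i\rangle$. It is therefore a small submodel of $M$ containing $M^i$. Its diagram is definable from
$$\langle\operatorname{tp}(a_i^{t_\alpha},a_i^{t_\beta}):\alpha\le\beta<\delta_i\rangle,$$
which is predictable by two applications of 1.8(c). Hence each $\operatorname{tp}(a_i^{t_\alpha},a_i)$ is predictable.

Given a partial function $e$ from $\nu$ to $M$, let $e_\alpha$ be its restriction to $e^{-1}[M_{t_\alpha}]$. For almost all $i$, $e\restriction i=\bigcup_{\alpha<\delta_i}e_\alpha\restriction i$. The types $\operatorname{tp}(e_\alpha\restriction i,a_i^{t_\alpha})$ locate this tuple in $a_i$. By 1.8(c), $\operatorname{tp}(e\restriction i,a_i)$ is predictable.

3) Let $(R_i,c_i)$ be the type $\operatorname{tp}(N^i,a_i^s)$. By saturation there is an embedding of $R_i$ into $N$ taking $c_i$ to $(\operatorname{id}_{N^i},a_i^s)$. Let $a_i^t$ be this embedding, viewed as a tuple. The joint type of $N^i$, $a_i^s$ and $a_i^t$ is definable from $(R_i,c_i)$.

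4) Let $(R_i,c_i)$ be least such that $c_i$ has the type of $a_i^s$ and $R_i$ is a limit over the range of $c_i$. This pair is predictable. Inside $M_s$, choose a limit $P^t_i$ over a small model containing $P^s_i\cup D_i$. By 1.3(1) there is an isomorphism $a^t_i:R_i\to P_i^t$ taking $c_i$ to $a_i^s$. These tuples are as required.

5) Choose a club $E$ such that $B\le M_s^{i_0}$ and $M^i_s\le P^s_i\le M_s^{i^+}$ for $i\in E$. Start 1.4 with a limit over an independent amalgam of $A$ and $M_s^{i_0}$ over $B$. At step $i$, prescribe the *least free type* of $N^i$ over $P^s_i$, meaning the one for which $\operatorname{tp}(N^i,a^s_i)$ is least. This type is a definable function of $N^i$ and $\operatorname{tp}(M_s^i,a_i^s)$, so it is predictable. Apply (3) and transitivity. $\square_{1.13}$

**1.14 Claim.** If there is no determining square, then the committed positions satisfy $(*)_1$.

*Proof.* Let $t$ be given and put $M=M_t$. By 1.13(4), choose $t_0\ge t$ with the same model such that $P_i^{t_0}$ is a limit over $P^t_i$ for almost all $i$. Take a club $E$ on which this holds, $M^i$ is a limit model, and
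$$M^i\le P^t_i\le P_i^{t_0}\le M^{i^+}.$$
We build models $N_\eta$ by 1.4, starting from a limit $A$ over $B=M^{i_0}$.

At step $i$, let $\sigma=\eta\restriction i$ and let $R$ represent the least free type of $N^i_\eta$ over $P^t_i$. Then $A\downarrow_BP^t_i$ in $R$. The square $(B,A,P^t_i,R)$ is not determining. So there are a small $C_\sigma\ge P^t_i$ and two independent amalgams of $R$ and $C_\sigma$ over $P^t_i$ which give $A$ different types $p^0_\sigma,p^1_\sigma$ over $C_\sigma$. By universality we may take $C_\sigma\le P_i^{t_0}$. Offer the two resulting types of $N^i_\eta$ over $C_\sigma$. They are free by transitivity.

Both offers extend the least free type over $P^t_i$. By 1.13(3), every $N_\eta$ is the model of a position above $t$.

Define $\mathbf c(i,(\sigma,x))$ as follows. Read $x$ as the joint type of a tuple indexed by $A$ and the tuple $a_i^{t_0}$. Return $0$ if $x$ says that the first tuple has type $p^0_\sigma$ over $C_\sigma$, and return $1$ otherwise. This makes sense because $C_\sigma$ lies in the range of $a_i^{t_0}$.

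Choose $\eta$ for $\mathbf c$ by 1.9, and let $\tau=\tau(A/M)$, computed in $N_\eta$. This test is possible above $t$. Suppose $t'\ge t_0$ and a tuple $c'$ witnesses that $M_{t'}\in\tau$. By 1.13(1),
$$x_i=(\eta\restriction i,\operatorname{tp}(c',a_i^{t_0}))$$
is predictable. But $\mathbf c(i,x_i)=\eta(i)$ for all $i\in E$, a contradiction. $\square_{1.14}$

**1.15 Claim.** Suppose the committed position $s$ decides $M$, and $t'$ is any committed position with $M_s\le M_{t'}$. Then every special test over $M$ which is possible above $s$ is possible above $t'$. In particular, $(*)_2$ holds.

*Proof.* The test has the form $\tau(c/M)$, where $c$ lies in $N=M_t$ for some $t\ge s$. Extend $t$ by 1.13(5). There is then a club $E_0$ such that, for $i\in E_0$:

- $c$ lies in $N^i$, and $M_s^i\le P^s_i$;
- $N^i$ is a limit over $M^i_s$;
- $N^i\downarrow_{M^i_s}M_s$.

A *deviation at $i\in E_0$* is a triple $(C,D,r)$ such that:

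- (a) $C$ and $D$ are small, $P^s_i\le C\le M_s$, $D\le C$ and $D\le M$;
- (b) $r$ is a free type of $N^i$ over $C$ with base $M_s^i$;
- (c) $r$ agrees with the actual type of $N^i$ over $P^s_i$, but not with its actual type over $D$.

We first show that there is $i\in E_0$ with no deviation. Suppose instead that $(C_i,D_i,r^1_i)$ is a deviation at each $i\in E_0$. Let $r^0_i=\operatorname{tp}(N^i/C_i)$. By 1.13(4), choose $t_0\ge s$ with $D_i\subseteq P_i^{t_0}$ for almost all $i$. Choose a club $E\subseteq E_0$ with $C_i\le M_s^{i^+}$ for $i\in E$.

Build extensions $N_\eta$ of $M_s$ by 1.4. At step $i$, both $N^i$ and $N^i_\eta$ are limits over $M^i_s$. Let $g^i_\eta:N^i\to N^i_\eta$ be the least isomorphism over $M^i_s$. Viewing it as a tuple, prescribe
$$\operatorname{tp}(g^i_\eta/C_i)=r_i^{\eta(i)}.$$
For fixed $\eta$, the maps $g^i_\eta$ are predictable, being definable from three filtrations. By (c),
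$$\operatorname{tp}(g^i_\eta,a_i^s)=\operatorname{tp}(N^i,a_i^s),$$
and the right side is predictable by 1.13(1). Thus $\operatorname{tp}(N^i_\eta,a^s_i)$ is predictable. By 1.13(3), $N_\eta$ is the model of a position above $s$.

Read $x$ as the joint type of a tuple indexed by $N^i$ and the tuple $a_i^{t_0}$. Let $\mathbf c(i,x)=0$ exactly when $x$ says that the first tuple has type $r^0_i\restriction D_i$ over $D_i$. Choose $\eta$ for $\mathbf c$ by 1.9.

Suppose $e$ embeds $N_\eta$ over $M$ into the model of a position above $t_0$. By 1.13(1) and the predictability of $g^i_\eta$, the types $x_i=\operatorname{tp}(e\circ g^i_\eta,a_i^{t_0})$ are predictable. Since $e$ fixes $D_i$, we have $\mathbf c(i,x_i)=\eta(i)$ for almost all $i$, which is impossible.

So the test "$N_\eta$ embeds over $M$" is possible above $s$ but not above $t_0$. This contradicts the assumption that $s$ decides $M$.

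Now fix $i\in E_0$ with no deviation, and a small $A\le N$ containing $N^i\cup P^s_i$. Apply 1.13(5) to $t'$. We obtain $t''\ge t'$ and an embedding $f:A\to M_{t''}$ over $P_i^s$ with $f(A)\downarrow_{P_i^s}M_{t'}$.

Let $D\le M$ be small, and take a small $C\le M_s$ containing $D\cup P^s_i$. By transitivity, $\operatorname{tp}(f\restriction N^i/C)$ is free with base $M^i_s$. It agrees with the actual type of $N^i$ over $P^s_i$. As there is no deviation at $i$, it also agrees with the actual type over $D$. Hence $f(c)$ witnesses that $M_{t''}\in\tau(c/M)$. $\square_{1.15}$

**1.16 Theorem.** In Context 1.1, assume $2^\lambda<2^{\lambda^+}<2^{\lambda^{++}}$. If uniqueness fails, then
$$I(\lambda^{++},\mathfrak K)=2^{\lambda^{++}}.$$

*Proof.* If there is a determining square, use 1.11. Otherwise apply 1.7 to the committed positions, using 1.13(2), 1.14 and 1.15. $\square_{1.16}$

$$*\qquad*\qquad*$$

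We turn to $L_{\omega_1,\omega}$. The models of a complete sentence can be presented as the class $K$ of atomic models of a complete countable theory, ordered by $\prec$. Assume that $K$ has an uncountable model. From now on, types are first order types unless stated otherwise, and all sets lie in atomic models.

Let $S_{\rm at}(X)$ be the set of types over $X$ of finite tuples $a$ such that $X\cup a$ is atomic. The class is *$\omega$-stable* if $S_{\rm at}(M)$ is countable for countable $M$. For a model $M$, write $X\downarrow_MY$ if, for each finite $a$ from $X$, the type $\operatorname{tp}(a/M\cup Y)$ does not split over some finite subset of $M$.

Call $K$ *$m$-good* if there is a primary model over the union of every independent system $\langle M_u:u\subsetneq m\rangle$ of countable models. These are the stable diagrams of [Sh:87b], and we use them only through Fact 1.18. The class is *excellent* if it is $\omega$-stable and $m$-good for all $m$. The cases $m\le1$ are trivial.

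**1.17 Fact** ([Sh:87a], [Sh:87b]; see [Bal09]). 1) Suppose $2^{\aleph_0}<2^{\aleph_1}$, $\psi\in L_{\omega_1,\omega}$ and $1\le I(\aleph_1,\psi)<2^{\aleph_1}$. Then some complete sentence implying $\psi$ has an uncountable model, and the atomic class of any such sentence is $\omega$-stable.

2) Suppose $K$ is $\omega$-stable. Every $p\in S_{\rm at}(M)$ does not split over some finite $d\subseteq M$. For atomic $X\supseteq M$, it has a unique extension in $S_{\rm at}(X)$ which does not split over $d$. This *free extension* is independent of the choice of $d$. Moreover, $\downarrow$ is symmetric, and $|S_{\rm at}(M)|\le\|M\|$.

3) An excellent class has models in all infinite cardinalities.

**1.18 Fact** ([Sh:87b]; see [Bal09]). Let $\lambda=\aleph_n$, and suppose $K$ is $\omega$-stable and $m$-good for all $m\le n+1$.

1) There is a primary model over $M\cup a$ whenever $\|M\|\le\lambda$, $a$ is finite and $M\cup a$ is atomic. There is a primary model over $M_1\cup M_2$ whenever $M_0\prec M_1,M_2$ have a common cardinality below $\lambda$ and $M_1\downarrow_{M_0}M_2$.

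2) Suppose also that $2^{\aleph_k}<2^{\aleph_{k+1}}$ for $k\le n+1$, and that $K$ is not $(n+2)$-good. Then $K$ has $(\lambda,2)$-non-uniqueness. That is, there are $B\prec A,C$ of size $\lambda$ with two independent amalgams which do not embed into a common atomic model over $A\cup C$. The base $B$ can be taken full. In particular, it realizes $S_{\rm at}(M)$ for every $M\prec B$ of size less than $\lambda$.

Part (1) is Shelah's upward transfer of goodness. Part (2) comes from his weak diamond step from $(\mu,k+1)$-non-uniqueness to $(\mu^+,k)$-non-uniqueness, applied $n$ times. Neither involves counting models.

**1.19 Claim.** If $K$ is $\omega$-stable and $m$-good for all $m\le n+1$, then $(K,\prec,\downarrow)$ satisfies Context 1.1 for $\lambda=\aleph_n$.

*Proof.* We first recall two standard consequences of 1.17(2). Suppose $X\downarrow_MY$. By symmetry and atomicity, every formula over $M\cup Y$ satisfied by a tuple from $X$ is satisfied by a tuple from $M$. Hence:

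$(\dagger)$ A formula isolating a type over $M\cup Y$ also isolates a type over $M\cup Y\cup X$.

So if $W$ is atomic over $M\cup Y$, then $\operatorname{tp}(X/M\cup Y)$ has only one extension to $M\cup Y\cup W$. Therefore $X\downarrow_MY\cup W$. We call this *dominance*.

Clauses 1.1(b),(d) follow directly from 1.17(2).

For (c), resolve $A$ into a continuous chain $\langle A_j\rangle$ with $A_0=B$ and $A_{j+1}$ primary over $A_j\cup\{a_j\}$. Starting from $C_0=C$, realize over $C_j$ the free extension of the image of $\operatorname{tp}(a_j/A_j)$. Let $C_{j+1}$ be primary over $C_j$ and this realization. The embedding of $A_j$ extends to $A_{j+1}$, and dominance and (d) show that the union is an independent amalgam.

The same argument over a countable base gives joint embedding. Free extensions of a non-algebraic type show that no model of size $\le\lambda$ is maximal, so small models exist. By 1.18(1) and amalgamation, Galois types of finite tuples over small models are their first order types. Thus $K$ is Galois stable in $\lambda$, and universal extensions exist by the usual construction (see [Bal09]). This proves (a).

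It remains to prove (e). Consider an independent chain $\langle B_i,A_i:i\le\delta\rangle$ of limit length. Put $B=B_\delta$ and $A=A_\delta$, and assume:

$(\oplus)$ For every finite $d\subseteq A$ there are arbitrarily large $i<\delta$ for which $A_i$ is universal over some model $D$ with $B_i\cup d\subseteq D\prec A_i$.

This holds under the hypothesis of (e). It also holds for a chain witnessing that $A$ is a limit over $B$, with all $B_i=B$. So it suffices to show that $(\oplus)$ determines $A$ up to isomorphism over $B$. Note that $A_i\downarrow_{B_i}B$ for every $i$.

*Case 1: $\lambda=\aleph_0$.*

Let $d\subseteq A$ be finite, and let $c$ realize a type in $S_{\rm at}(B\cup d)$. Choose $i$ and $D$ as in $(\oplus)$ so that $\operatorname{tp}(cd/B)$ does not split over a finite subset of $B_i$. By amalgamation and universality, there is $c'$ in $A_i$ with $\operatorname{tp}(c'd/B_i)=\operatorname{tp}(cd/B_i)$. Both types extend freely to $B$, so they agree over $B$. Thus $A$ realizes $S_{\rm at}(B\cup d)$ for every finite $d\subseteq A$. Back-and-forth completes this case.

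*Case 2: $\lambda>\aleph_0$.*

Call $M\prec A$ *short* if it is the last member of a continuous chain $\langle M_j:j\le\alpha\rangle$ with $\alpha<\lambda$, $M_0=B$, and $M_{j+1}$ primary over $M_j$ and one element. We show that $A$ realizes every $p\in S_{\rm at}(M)$ for short $M$. A back-and-forth of length $\lambda$ through short submodels then gives the required isomorphism.

Let $p$ not split over the finite set $d\subseteq M$, and let $p^*$ be its free extension to $A$. A *$p$-sequence over* a model $D\prec A$ containing $d$ is a sequence in $A$ each of whose terms realizes $p^*$ over $D$ and the earlier terms. Its type over $D$ does not split over $d$. It remains a $p$-sequence over any larger model from which it is independent over $D$.

Take $i$ and $D$ for $d$ from $(\oplus)$. By universality, $A_i$ contains a $p$-sequence $I=\langle c_\xi:\xi<\lambda\rangle$ over $D$. Since $B\downarrow_{B_i}A_i$, we have $B\downarrow_DI$. Hence $\operatorname{tp}(I/D\cup B)$ does not split over $d$. Choose a countable $D^0\prec D$ containing $d$ such that $B^0=D^0\cap B_i\prec B_i$ and $D^0\downarrow_{B^0}B_i$. Then
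$$D^0\downarrow_{B^0}B\qquad\text{and}\qquad I\downarrow_{D^0}B.$$

Extend $B^0$ to a filtration $\langle B^\zeta:\zeta<\lambda\rangle$ of $B$ with $\|B^\zeta\|=|\zeta|+\aleph_0$. Using 1.18(1), choose $D^{\zeta+1}\prec A$ primary over $D^\zeta\cup B^{\zeta+1}$, and take unions at limits. Dominance preserves $D^\zeta\downarrow_{B^\zeta}B$. By $(\dagger)$, the union $D'$ is constructible over $D^0\cup B$. By dominance again, $I$ is a $p$-sequence over the model $D'\supseteq B$.

Next, for each finite $e\subseteq A$, all but finitely many $c_\xi$ realize $p^*$ over $D'\cup e$. Otherwise take exceptions $\xi_0<\xi_1<\cdots$. Put $D'_0=D'$, and let $D'_{k+1}\prec A$ be primary over $D'_k\cup c_{\xi_k}$. By dominance, $\langle c_{\xi_l}:l\ge k\rangle$ is a $p$-sequence over $D'_k$. The type of $e$ over $\bigcup_kD'_k$ does not split over a finite subset of some $D'_k$. By symmetry, $c_{\xi_k}$ realizes $p^*$ over $D'_k\cup e$, a contradiction.

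Finally, let $\theta$ be large. Take $X\prec(H(\theta),\in)$ of size less than $\lambda$ which contains $d$ and the chain $\langle M_j\rangle$, and includes $\alpha+1$. Put $Z_j=M_j\cap X$ and $Z=Z_\alpha$. By elementarity, $Z\downarrow_{Z_j}M_j$.

We show by induction that $M_j$ is atomic over $B\cup Z_j$. If this holds for $j$, then by $(\dagger)$ the model $M_j$ is atomic over $B\cup Z_k$ for all $k\ge j$. This handles limit steps. At a successor step, $X$ contains a construction of $M_{j+1}$, and $Z_{j+1}$ is closed in that construction. So $M_{j+1}$ is atomic over $M_j\cup Z_{j+1}$, and transitivity of atomicity applies.

Thus $M$ is atomic over $B\cup Z$. Since $|Z|<\lambda$ and each finite subset of $Z$ excludes only finitely many $\xi$, some $c_\xi$ realizes $p^*$ over $B\cup Z$. Then $c_\xi\downarrow_ZB$, and dominance gives $c_\xi\downarrow_ZM$. Hence $c_\xi$ realizes $p$. $\square_{1.19}$

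**1.20 Theorem.** 1) Let $K$ be an $\omega$-stable atomic class with an uncountable model, and let $m$ be least such that $K$ is not $m$-good. If $2^{\aleph_0}<2^{\aleph_1}<\cdots<2^{\aleph_m}$, then
$$I(\aleph_m,K)=2^{\aleph_m}.$$

2) Assume $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n<\omega$. If a complete sentence $\psi\in L_{\omega_1,\omega}$ has an uncountable model and $I(\aleph_n,\psi)<2^{\aleph_n}$ for all $n\ge1$, then $\psi$ is excellent.

3) Under the same cardinal arithmetic, every $\psi\in L_{\omega_1,\omega}$ with an uncountable model either has models in all infinite cardinalities or has $2^{\aleph_n}$ models in $\aleph_n$ for some $n\ge1$.

*Proof.* 1) Write $m=n+2$ and $\lambda=\aleph_n$. By 1.19 we are in Context 1.1. Let $B$ be the base supplied by 1.18(2). We check that $B$ is a limit model.

For $\lambda=\aleph_0$, all countable atomic models are isomorphic. For $\lambda>\aleph_0$, take a continuous chain of length $\lambda$ in which each successor model is a limit over its predecessor. Its union is a limit model by 1.1(e). As $\lambda$ is regular, the union realizes all atomic types over its submodels of smaller size. Back-and-forth through primary models shows that it is isomorphic to $B$.

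So uniqueness fails in the sense of 1.2(2), and 1.16 applies.

2) The class is $\omega$-stable by 1.17(1), and it is $m$-good for every $m$ by (1).

3) If the second alternative fails, apply (2) to the complete sentence given by 1.17(1), and then use 1.17(3). $\square_{1.20}$

**1.21 Remark.** 1) By the examples of [HaSh:323], no finite set of the cardinals $\aleph_n$ suffices in 1.20(2).

2) We have not proved that $\mu_{\rm unif}(\aleph_{n+1},2^{\aleph_n})=2^{\aleph_{n+1}}$. Theorem 1.20 makes the model-theoretic dichotomy independent of that question.

3) Theorem 1.16 assumes the relation $\downarrow$ of 1.1. We do not claim that every good $\lambda$-frame with few models carries such a relation, so the corresponding statement for arbitrary good frames is not settled here.
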